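\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\N{\mathcal N}\def\F{\mathcal F}\def\k{\mathsf k}\def\e{\varepsilon}
\begin{document}
\title[Unbounded Sobolev orbits on the sphere]{Multilinear estimates for zonal harmonics and unbounded Sobolev orbits for the cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct unbounded Sobolev orbits for the defocusing cubic Schr\"odinger equation in two curved geometries. On $S^2$, for $s>0$ small, a generic zonal datum in $H^s$ has a global solution which is unbounded in $H^s$. On $\R\times S^3$ the same holds for generic small data, without symmetry, for every $s>1$. Both results rest on the fact that the interaction of spherical harmonics is governed by the lowest frequencies involved.
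\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a Riemannian manifold with Laplace operator $\Delta$. We study the long time behaviour of the solutions of
\begin{equation}\label{nls}
iu_t+\Delta u=F(u):=|u|^2u,\qquad u|_{t=0}=u_0 .
\end{equation}
The conserved quantities $\int|u|^2$ and $\int|\nabla u|^2+\frac12|u|^4$ control the $L^2$ and $H^1$ norms. Whether another Sobolev norm can be unbounded along a trajectory is a question which Bourgain \cite{Bo} asked for $X=\T^2$ and $s>1$.

On flat manifolds much is known. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained arbitrarily large finite growth on $\T^2$ for $s>1$, and Guardia and Kaloshin \cite{GK} estimated the time needed. Finite growth in the range $0<s<1$ is studied in \cite{Ha,GHHMP}. Unbounded orbits were found on $\R\times\T^d$, $2\le d\le4$, for large $s$, by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV}, and a recent preprint of Chen \cite{Ch} constructs infinite cascades on $\T^2$. On curved manifolds there are upper bounds \cite{Zh,PTV}, but to our knowledge no unbounded orbit of \eqref{nls} was known on a sphere, or on the product of a sphere and a line.

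Denote by $H^s_z(S^2)$ the space of $H^s$ functions depending only on the distance to a fixed pole. The Cauchy problem is locally well-posed in this space for every $s>0$ (see Section 4.1).

\begin{theorem}\label{t1}
There exists $s_0>0$ such that, for $0<s<s_0$, there is a dense $G_\delta$ subset of $H^s_z(S^2)$ of data whose solution exists for all $t\ge0$ and satisfies
$$\limsup_{t\to+\infty}\|u(t)\|_{H^s}=+\infty .$$
\end{theorem}

On $\R\times S^3$, Deng, Zhang and Zhao \cite{DZZ} proved that for $s\ge1$ the data with $\|u_0\|_{H^s}<\eta_0(s)$ have global solutions, with continuous dependence and persistence of regularity.

\begin{theorem}\label{t2}
Let $s>1$. For $u_0$ in a dense $G_\delta$ subset of the ball $\|u_0\|_{H^s(\R\times S^3)}<\eta_0(s)$, one has $\limsup_{t\to+\infty}\|u(t)\|_{H^s}=+\infty$.
\end{theorem}

Some comments are in order. The Hopf map lifts the solutions of Theorem \ref{t1} to $S^3$. The number $s_0$ is absolute but small, and these solutions have infinite energy. We do not obtain unbounded orbits on the compact sphere for $s\ge s_0$; in particular Bourgain's question on $S^2$ in its original range $s>1$ is not answered here. Theorem \ref{t2} does concern finite energy solutions and the whole range $s>1$.

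Our starting point is the discovery by Burq, G\'erard and Tzvetkov \cite{BGT2,BGT3} that the $L^2$ norm of a product of spherical harmonics is bounded independently of the highest frequency, which they combined with the arithmetic of the spectrum to prove well-posedness. We use this principle in both directions. As an upper bound, it decouples high frequencies from an arbitrary smooth background. As an asymptotic equality for zonal harmonics, it shows that low frequencies act on much higher ones with a strength which does not decay.

To state the main step, normalize the measure of $S^2$ and index the zonal harmonics by the odd integers $x\geq1$:
$$e_x=\sqrt x\,P_{(x-1)/2}(\cos\theta),\qquad -\Delta e_x=\lambda_xe_x,\qquad \lambda_x=(x^2-1)/4 .$$
They form an orthonormal basis of $L^2_z$. Put $\Gamma(x_1,\dots,x_4)=\int e_{x_1}e_{x_2}e_{x_3}e_{x_4}$,
$$\N(Z)_x=\sum_{x_1^2+x_2^2=x_3^2+x^2}\Gamma(x_1,x_2,x_3,x)Z_{x_1}Z_{x_2}\overline{Z_{x_3}},\qquad |Z|_s^2=\sum_x x^{2s}|Z_x|^2 .$$

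\begin{theorem}\label{t3}
Let $s>0$, $s\ne1$, and $K>1$. There exist $T,C>0$ with the following property. For every $\kappa\in\,]0,\frac1{10}[$ and every large enough $M$, there are a set $\Lambda$ of at most $C$ odd integers in $[M/C,CM]$, at mutual distances at least $M^{1/2}/C$, and $Z^0\in\C^\Lambda$ with $1/C\le|Z^0|\le C$, such that:
\begin{enumerate}
\item[(i)] If $x,y,z\in\Lambda$ and $b$ is odd and positive, then either $|x^2+y^2-z^2-b^2|\ge M^{1/2}$, or $x^2+y^2-z^2=b^2$ and $b\in\Lambda$.
\item[(ii)] If $x,y\in\Lambda$ and $x^2+y^2=b^2+b'^2$ with $\{b,b'\}\ne\{x,y\}$, then $|\Gamma(x,y,b,b')|\le C\kappa\log M$.
\item[(iii)] If $Z:[0,T]\to\C^\Lambda$ satisfies $Z(0)=Z^0$ and $|i\dot Z-\N(Z)|\le M^{-\kappa}$, then $|Z(T)|_s\ge K|Z^0|_s$.
\end{enumerate}
\end{theorem}

The coefficients $\Gamma$ are far from constant, so the toy model of \cite{CKSTT} is not available. We use instead a cycle of resonances carrying an explicit periodic solution. This is related to the beating effects of \cite{GV,GT}, and to Nekhoroshev's examples of fast drift along a line of constant frequency combinations \cite{Ne}. The passage from large growth near every smooth datum to generic unboundedness is the Baire argument proposed by Hani \cite{Ha}.

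Section 2 contains the eigenfunction estimates and Section 3 the proof of Theorem \ref{t3}. Theorems \ref{t1} and \ref{t2} are proved in Sections 4 and 5. Throughout, $L=\log M$.

\section{Multilinear estimates for zonal harmonics}
\subsection{Upper bounds}
We recall from \cite[Chap.~8]{Sz} that $|e_x|^2\lesssim\min(x,1/\sin\theta)$ and
\begin{equation}\label{lap}
e_x=\frac2{\sqrt{\pi\sin\theta}}\Big(\cos\big(\tfrac{x\theta}2-\tfrac\pi4\big)+O\big(\tfrac1{x\sin\theta}\big)\Big).
\end{equation}

\begin{lemma}\label{upper}
In each statement let $m$ be the smallest frequency.
\begin{enumerate}
\item $\|e_xe_y\|_{L^2}^2\lesssim\log(1+m)$ and $\|e_x\|_{L^{8/3}}\lesssim1$.
\item If $|x_1+x_2-x_3-x_4|\ge d$ and $\big||x_1-x_2|-|x_3-x_4|\big|\ge d$, then $|\Gamma(x_1,\dots,x_4)|\lesssim1+\log_+(m/d)$.
\item For zonal $g$, $|\int(e_x^2-e_y^2)g|\lesssim\|g\|_{C^1}\log(1+m)/m$.
\end{enumerate}
\end{lemma}
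\begin{proof}
The pointwise bound gives (1). For (2), parity reduces the integral to $\theta\le\pi/2$. The region $\theta\le1/m$ and the remainders in \eqref{lap} contribute $O(1)$. What is left is a combination of the integrals
$$\int_{1/m}^{\pi/2}\cos\Big(\frac\theta2\sum_j\sigma_jx_j-\frac\pi4\sum_j\sigma_j\Big)\frac{d\theta}{\sin\theta},\qquad\sigma_j=\pm1 .$$
If $|\sum\sigma_j|=2$ this is a sine integral, and if $|\sum\sigma_j|=4$ the frequency exceeds $m$; both are $O(1)$. If $\sum\sigma_j=0$ then $|\sum\sigma_jx_j|\ge d$, which gives the logarithm. Finally (3) follows from
$$e_x^2\sin\theta=\tfrac2\pi(1+\sin x\theta)+O\big(\min(1,(x\sin\theta)^{-1})\big).\qedhere$$
\end{proof}

Let $G(x,y,z)=\int e_xe_ye_z$ and $A_j=4^{-j}\binom{2j}j$. By Adams' formula \cite{Ad}, $G$ vanishes unless $|x-y|<z<x+y$ and $x+y+z\equiv3\pmod 4$, and then
\begin{equation}\label{adams}
G=\frac{2\sqrt{xyz}}{x+y+z-1}\,\frac{A_{(y+z-x-1)/4}A_{(x+z-y-1)/4}A_{(x+y-z-1)/4}}{A_{(x+y+z-3)/4}} .
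\end{equation}
Since $A_j=(\pi(j+\frac14))^{-1/2}(1+O(\frac1{j+1}))$, we get
\begin{equation}\label{gaunt}
G=\frac8\pi\,\frac{\sqrt{xyz}\,(1+O(1/d))}{\sqrt{(z^2-(x-y)^2)((x+y)^2-z^2)}},\quad d=\min(z-|x-y|,\,x+y-z).
\end{equation}

\begin{lemma}\label{right}
Let $m=\min(x,y)$ and $|z^2-x^2-y^2|\le xy/2$. If $g$ is zonal with frequencies at most $\varrho\le m/100$, then $|\int g\,e_xe_ye_z|\lesssim\varrho^{1/2}m^{-1/2}\|g\|_{L^\infty}$.
\end{lemma}
\begin{proof}
The function $ge_z$ has norm at most $\|g\|_{L^\infty}$ and involves only the $e_{z'}$ with $|z'-z|<\varrho$. For those, $|z'^2-x^2-y^2|\le xy$, so $G(x,y,z')\lesssim m^{-1/2}$ by \eqref{gaunt}.
\end{proof}

\subsection{Asymptotics of the interaction coefficients}
Write $\Gamma_{xy}=\Gamma(x,x,y,y)$ and $\k=2/\pi^2$.

\begin{lemma}\label{asym}
There are constants $C_0,C_1$ such that, for distinct $x,y$ of comparable size,
$$\Gamma_{xy}=\k\log\frac{x^2y^2}{|x^2-y^2|}+C_0+O(|x-y|^{-1/2}),\qquad\Gamma_{xx}=3\k\log x+C_1+O(x^{-1/2}).$$
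Moreover there is a smooth function $\gamma>0$, homogeneous of degree $0$, on the cone
\begin{equation}\label{cone}
0<|x_1-x_2|<|x_3-x_4|<x_3+x_4<x_1+x_2 ,
\end{equation}
such that $\Gamma=\gamma+O(M^{-1/2})$ when all $x_j\equiv1\pmod4$ and $(x_j/M)$ stays in a compact subset of the cone.
\end{lemma}
\begin{proof}
In each case $\Gamma=\sum_{z\equiv1(4)}G(x_1,x_2,z)G(x_3,x_4,z)$. Put $b(z)=zA_{(z-1)/4}^4=8\k/z+O(z^{-2})$ and $h_x(z)=(1-z^2/4x^2)^{-1/2}$. For $x<y$, \eqref{adams} gives
$$\Gamma_{xy}=\sum_{z<2x}b(z)h_x(z)h_y(z)\big(1+O(\tfrac1{2x-z})\big).$$
The remainders sum to $O((y-x)^{-1/2})$, and $\sum_{z<2x}b(z)=2\k\log x+\mathrm{const}+O(1/x)$. The function $(h_xh_y-1)/z$ is increasing. Hence, up to $O((y-x)^{-1/2})$, the rest of the sum equals
$$2\k\int_0^{2x}(h_xh_y-1)\frac{dz}z=\k\log\frac{4y^2}{y^2-x^2}.$$
Next, $G(x,x,z)^2=b(z)\,\pi A_{(2x-z-1)/4}^2\,\frac{x^2}{2x+z}\,(1+O(1/x))$. Its main part is
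$$8\k\Big(\frac1z+\frac1{2(2x-z)}-\frac1{2(2x+z)}\Big),$$
which produces $3\k\log x$ plus a constant. The corrections of size $z^{-2}$ and $(2x-z)^{-2}$ sum to constants up to $O(x^{-1}\log x)$. Finally, on \eqref{cone}, formula \eqref{gaunt} makes $\Gamma$ a Riemann sum over $|x_3-x_4|<z<x_3+x_4$ for a positive integrand whose only singularities are inverse square roots at the two endpoints.
\end{proof}

\section{Growth in the resonant system}
In this section we prove Theorem \ref{t3}. Every choice made in Sections 3.1 and 3.2 depends only on $s$ and $K$.

\subsection{A cycle of resonances}
Let $J\ge5$ be odd. For $1\le i\le J$ let $\rho_i>1$ be a quotient of two integers congruent to $1$ modulo $4$, and put $p_i=(\rho_i+\rho_i^{-1})/2$, $q_i=(\rho_i-\rho_i^{-1})/2$. On $\R^J$, with coordinates $\xi_0,\dots,\xi_{J-1}$ and the convention $\xi_J=\xi_0$, consider the linear forms
$$\alpha_i=p_i\xi_i-q_i\xi_{i-1},\qquad\beta_i=p_i\xi_{i-1}-q_i\xi_i .$$
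Since $p_i^2-q_i^2=1$,
\begin{equation}\label{link}
\xi_{i-1}^2+\alpha_i^2=\xi_i^2+\beta_i^2 .
\end{equation}
We call \eqref{link} the $i$th \emph{link}, and denote by $\F$ the set of the $3J$ forms $\xi_i,\alpha_i,\beta_i$. No two of them are proportional.

\begin{lemma}\label{macro}
One can choose $J$, $\rho_1=\dots=\rho_{J-1}$, $\rho_J$ and $\xi^0\in\R^J$ so that the numbers $\nu(\xi^0)$, $\nu\in\F$, are positive and distinct, $p_J/q_J>(p_1/q_1)^{J-1}$, and
$$Q=\sum_i\alpha_i(\xi^0)^{2s}\Big/\sum_i\beta_i(\xi^0)^{2s}$$
satisfies $Q<1/(4K^2)$ if $s>1$, and $Q>4K^2$ if $s<1$.
\end{lemma}
\begin{proof}
Write $p,q$ for $p_1,q_1$ and take $\xi^0_i=r^{i-J+1}$ for $0\le i<J$, with $1<r<p/q$. Let $r\to p/q$ and $\rho_J\to1$. All the forms remain positive. For $i<J$ we have $\alpha_i\to\xi^0_{i-1}/q$ and $\beta_i\to0$, while $\alpha_J\to\xi_0^0$ and $\beta_J\to1$. If we then let $J\to\infty$, $Q$ tends to $q^{-2s}/((1+q^{-2})^s-1)$, which is equivalent to $q^{2-2s}/s$ as $q\to\infty$. So we fix $q$ large, then $J$, then $r$ and $\rho_J$. A small perturbation of $\xi^0$ makes the values distinct.
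\end{proof}

Because $\alpha_i-\beta_i=\rho_i(\xi_i-\xi_{i-1})$ and $\alpha_i+\beta_i=(\xi_i+\xi_{i-1})/\rho_i$, the quadruple $(\xi_{i-1},\xi_i,\alpha_i,\beta_i)(\xi^0)$ lies in the cone \eqref{cone}. Let $\gamma_i>0$ be the value of $\gamma$ there.

\subsection{An explicit solution of a model system}
Given $\delta^0\in\R^J$ on which no form of $\F$ vanishes, and numbers $\sigma_\nu\ge0$, consider
\begin{equation}\label{model}
i\dot V_\nu=\omega_\nu V_\nu+\mathcal L_\nu(V),\qquad\omega_\nu=\sigma_\nu+\sum_{\mu\in\F}E_{\nu\mu}|V_\mu|^2 .
\end{equation}
Here $\mathcal L_\nu$ is the derivative with respect to $\overline{V_\nu}$ of $4\sum_i\gamma_i\,\mathrm{Re}(V_{\xi_{i-1}}V_{\alpha_i}\overline{V_{\xi_i}V_{\beta_i}})$. With the forms evaluated at $\xi^0$ unless otherwise indicated,
\begin{align*}
E_{\nu\mu}&=4\k\log\frac{\nu^2\mu^2}{|\nu^2-\mu^2|}+4C_0\qquad(\mu\ne\nu),\\
E_{\nu\nu}&=9\k\log\nu-2\k\log|2\nu(\delta^0)|+2C_0+C_1 .
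\end{align*}
Put $|V|_s^2=\sum\nu(\xi^0)^{2s}|V_\nu|^2$.

\begin{lemma}\label{explicit}
There exist $\delta^0$, $(\sigma_\nu)$ with $\sigma_{\xi_i}=0$, $T>0$ and a solution $V\neq0$ of \eqref{model} with $|V(T)|_s\ge\frac32K|V(0)|_s$.
\end{lemma}
\begin{proof}
Let $\Theta>0$. As $J$ is odd, the equations $2\gamma_iz_{i-1}z_i=\Theta$ (with $z_J=z_0$) have a positive solution, and $z_i=O(\Theta^{1/2})$. Direct substitution shows that
$$W_{\xi_i}=z_i,\qquad W_{\alpha_i}=\cos\Theta\tau,\qquad W_{\beta_i}=-i\sin\Theta\tau$$
solves $i\dot W=\mathcal L(W)$; in the equation for $W_{\xi_i}$ the two adjacent links cancel. Therefore $V_\nu=e^{-i\int\omega_\nu}W_\nu$ solves \eqref{model} provided
\begin{equation}\label{match}
\omega_{\xi_{i-1}}+\omega_{\alpha_i}-\omega_{\xi_i}-\omega_{\beta_i}\equiv0,\qquad1\le i\le J .
\end{equation}
The left side is an affine function of $\sin^2\Theta\tau$. Its constant term is removed by the choice of $\sigma_{\alpha_i}-\sigma_{\beta_i}$. Its slope is $2\k\log|\alpha_i(\delta^0)\beta_i(\delta^0)|$ plus a number independent of $\delta^0$, $\sigma$ and $\Theta$. So it suffices to solve
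$$|\alpha_i(\delta)\beta_i(\delta)|=c_i,\qquad1\le i\le J,$$
for given $c_i>0$, with all coordinates $\delta_i>0$.

For $i<J$ and $\delta_{i-1}\ge0$, the function $-\alpha_i\beta_i$ increases from $0$ to $\infty$ on the half-line $\delta_i\ge(p/q)\delta_{i-1}$. Solving successively, we find $\delta_{J-1}=\phi(\delta_0)$, where $\phi$ is continuous on $[0,\infty[$, $\phi(\delta_0)>\delta_0$, and $\phi(\delta_0)\sim(p/q)^{J-1}\delta_0$ at infinity. Then $\beta_J=p_J\phi-q_J\delta_0$ is positive and tends to $+\infty$. The function $\alpha_J=p_J\delta_0-q_J\phi$ is negative at $0$ and tends to $+\infty$ by Lemma \ref{macro}. Hence $\alpha_J\beta_J=c_J$ for some $\delta_0>0$.

Take $\Theta$ small and $T=\pi/(2\Theta)$. If $s>1$ we start at $\tau=0$, so that the mass passes from the $\alpha_i$ to the $\beta_i$. If $s<1$ we start at $\tau=T$. Lemma \ref{macro} gives the conclusion.
\end{proof}

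\subsection{Choice of the frequencies}
By Lemma \ref{asym}, the self-interaction of a mode exceeds the terms in \eqref{model} by a factor $L$. We shall cancel it by giving each mode a twin at distance of order $M^{1/2}$. The shifts $\sigma_\nu$ will be produced by further modes of small mass.

Let $d$ be the product of the numerators and denominators of the $\rho_i$. Then $dp_i\equiv1$ and $dq_i\equiv0$ modulo $4$. Fix $\delta\in4d\Z^J$ with $\delta=M^{1/2}\delta^0+O(1)$, and put $Y=M^{1-2\kappa}$. Choose uniformly and independently
\begin{itemize}
\item $\xi_i\in d(1+4\Z)$ with $|\xi_i-M\xi_i^0|\le Y$;
\item $\zeta_\nu\in1+4\Z$ with $|\zeta_\nu-M\nu(\xi^0)-M^{1-\kappa}|\le Y$, for each $\nu\in\{\alpha_i,\beta_i\}$.
\end{itemize}
The set $\Lambda$ consists of the first copy $\{\nu(\xi)\}_{\nu\in\F}$, the second copy $\{\nu(\xi+\delta)\}_{\nu\in\F}$, and the $\zeta_\nu$. Its $8J$ elements are congruent to $1$ modulo $4$ and have the required size and spacing. Call $(x_1,x_2,x_3)\in\Lambda^3$ \emph{expected} if $x_3\in\{x_1,x_2\}$, or if the three lie in one copy, with $x_1,x_2$ forming one side of a link and $x_3$ on the other side.

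\begin{lemma}\label{generic}
With probability tending to $1$ as $M\to\infty$:
\begin{enumerate}
\item[(a)] for every triple which is not expected, $x_1^2+x_2^2-x_3^2$ is at distance more than $M^{1/2}$ from the perfect squares;
\item[(b)] for $x,y\in\Lambda$, the equation $x^2+y^2=b^2+b'^2$ has no solution with $0<\big||b-b'|-|x-y|\big|\le M^{1-3\kappa}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $x_j=\ell_j+o_j$, where $\ell_j$ is a linear form in the random variables and $o_j$ is $0$ or $\ell_j(\delta)\ne0$. Let $P=x_1^2+x_2^2-x_3^2$. Its quadratic part $P_2$ is not zero. We claim that $P-n$ is not a constant times the square of an affine function when $|n|\le M^{1/2}$. Otherwise $P_2$ has rank one, which leaves three cases.

If $\ell_1=\ell_2=\ell_3$, then $x_1=x_2$ and $P=(2x_1-x_3)^2-2(x_1-x_3)^2$. The last term is a constant of size $M$, a contradiction.

If, say, $\ell_2=\ell_3\ne\ell_1$, the linear part $2o_1\ell_1+2(o_2-o_3)\ell_2$ must be proportional to $\ell_1$. Then $x_2=x_3$ and the triple is expected.

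If the $\ell_j$ are distinct, they are linearly dependent. Since $J\ge5$, an inspection of the variables involved shows that they belong to one link. Write $\ell_3=c_1\ell_1+c_2\ell_2$; rank one means $c_1^2+c_2^2=1$. If $\ell_1,\ell_2$ are on opposite sides of the link, $c_1^2+c_2^2$ equals $p_i^2+q_i^2$ or $(1+p_i^2)/q_i^2$, both larger than $1$. So they are on the same side, and $P_2=\ell_4^2$ with $\ell_4$ the fourth form of the link. The linear part of $P$ is proportional to $\ell_4$ when the $x_j$ lie in one copy. Moving a single $x_j$ to the other copy adds a nonzero multiple of $\ell_j$ and destroys this. So the triple is expected, and the claim is proved.

After a fixed unimodular change of variables, $P-n=c\,t^2+Bt+B'$, where $c\ne0$ is independent of $M$ and $B,B'$ are polynomials in the other variables. By the claim, $D=B^2-4cB'$ is not the zero polynomial, so it vanishes with probability $O(1/Y)$. When $D\ne0$, the equation $(2ct+B)^2-4cw^2=D$ has $O(M^\e)$ solutions of polynomial size, by the divisor bound in $\mathbb Q(\sqrt c)$. Summing over $n$, the probability of failure is $O(M^{1/2+\e}/Y)$.

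(b) The equation reads $(x+y)^2-(b+b')^2=(b-b')^2-(x-y)^2\ne0$. For given $x-y$, the divisor bound leaves $O(M^{1-3\kappa+\e})$ values of $x+y$. If $x$ and $y$ have the same linear part, $x-y$ is constant and each value of $x+y$ has probability $O(1/Y)$. Otherwise $x-y$ takes $O(Y)$ values and each value of $(x,y)$ has probability $O(Y^{-2})$. In both cases failure has probability $O(M^{-\kappa+\e})$.
\end{proof}

Fix such a set $\Lambda$. For an expected triple, $x_1^2+x_2^2-x_3^2$ is the square of an element of $\Lambda$, so (a) gives (i). In the situation of (ii), we have $|b-b'|\ne|x-y|$. Then (b) and the identity used in its proof give $|x+y-b-b'|\gtrsim M^{1-6\kappa}$, and (ii) follows from Lemma \ref{upper}(2).

\subsection{Comparison with the model system}
Denote by $Z_\nu$ and $Z'_\nu$ the components of $Z$ on the two copies. We define $Z^0$ by
$$Z_\nu=Z_\nu'=V_\nu(0),\qquad|Z_{\zeta_\nu}|^2=\sigma_\nu/(2\k\kappa L).$$
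Let $Z$ be as in (iii). Since $\N$ preserves $|Z|^2$, $Z$ is bounded. By (a), $\N(Z)_x$ consists of the link terms and of $Z_x\sum_yQ_{xy}|Z_y|^2$, where $Q_{xx}=\Gamma_{xx}$ and $Q_{xy}=2\Gamma_{xy}$ for $y\neq x$. Multiplying $Z$ by a phase, we may subtract $4\k L$ from every $Q_{xy}$. Lemma \ref{asym} then shows that $Q_{xy}$ is $O(1)$ plus
$$-\k L\ \text{ if }x=y,\qquad\k L\ \text{ if $x,y$ are twins},\qquad2\k\kappa L\ \text{ if $y=\zeta_\nu$ and $x$ is a copy of $\nu$},$$
and is $O(1)$ for the other pairs. Exchanging the two copies changes the coefficients by $O(M^{-\kappa})$. The moduli $|Z_{\zeta_\nu}|$ are constant up to $O(M^{-\kappa})$. Thus, with $d_\nu=|Z_\nu'|^2-|Z_\nu|^2$,
$$i\dot Z_\nu=\Big(\k Ld_\nu+\tilde\sigma_\nu+\sum_\mu\big(E^1_{\nu\mu}|Z_\mu|^2+E^2_{\nu\mu}|Z'_\mu|^2\big)\Big)Z_\nu+\mathcal L_\nu(Z)+O(LM^{-\kappa}),$$
and the same equation holds with $Z$ and $Z'$ exchanged. Here $\tilde\sigma_\nu=\sigma_\nu+o(1)$ is common to both equations, and the real matrices $E^1,E^2$ are independent of $M$, with $E^1+E^2=E$.

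Let $D=(Z'_\nu-Z_\nu)_\nu$. Real frequencies do not affect moduli, so
$$|\dot D|\lesssim L|d|+|D|+LM^{-\kappa},\qquad|\dot d|\lesssim|D|+LM^{-\kappa}.$$
Gronwall's lemma applied to $|D|+L^{1/2}|d|$ bounds this quantity by $M^{-\kappa}e^{O(L^{1/2})}$ on $[0,T]$. In particular $L|d|\to0$, and $(Z_\nu)$ solves \eqref{model} up to an error $o(1)$. Since \eqref{model} does not depend on $M$, both copies converge to $V$ on $[0,T]$. The components $Z_{\zeta_\nu}$ tend to $0$, so Lemma \ref{explicit} gives (iii). This proves Theorem \ref{t3}.

\section{Strichartz estimates and the proof of Theorem \ref{t1}}
\subsection{Zonal Strichartz estimates and a first reduction}
We follow the proof of \cite[Proposition 4.1]{BGT3}. By Parseval's identity in time, Lemma \ref{upper}(1), and the bound $O(N_1^\e)$ for the number of solutions of $x^2+y^2=n$ with $x\sim N_1$ \cite[Lemma 3.2]{BGT2}, zonal functions with frequencies of sizes $N_1\le N_2$ satisfy
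\begin{equation}\label{bil}
\|e^{it\Delta}f_1\,e^{it\Delta}f_2\|_{L^2([0,2\pi]\times S^2)}\lesssim_\e N_1^\e\|f_1\|\,\|f_2\| .
\end{equation}
Norms without subscript are $L^2(S^2)$ norms. It is shown in \cite{BGT2} that a bilinear estimate with loss $N_1^{\e}$ gives local well-posedness in $H^s$ for $s>\e$, with Lipschitz dependence and persistence of regularity. That proof applies unchanged in the invariant subspace of zonal functions. Smooth solutions are global \cite{BGT1}.

Consequently, the data in $H^s_z$ whose solution exists on $[0,n]$ form a dense open set. The data whose solution exceeds the norm $n$ at some positive time form an open set, which is dense by the next statement. Theorem \ref{t1} then follows from Baire's theorem.

\begin{proposition}\label{inst}
There is $s_0>0$ such that the following holds for $0<s<s_0$. For every smooth zonal $v_0$ and all $\eta,n>0$, there is a smooth zonal $h_0$ with $\|h_0\|_{H^s}\lesssim\eta$ such that the solution with datum $v_0+h_0$ satisfies $\|u(t)\|_{H^s}>n$ for some $t>0$.
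\end{proposition}

Let $P_{\le N}$ be the orthogonal projector on the $e_x$ with $x\le N$, and $\Pi=P_{\le M^4}$. Let $V^p$ be the space of $L^2$-valued functions of bounded $p$-variation, the norm including the supremum. On intervals of length at most $2\pi$, for continuous $g$ and for zonal $g$ and $R$,
\begin{equation}\label{str}
\|e^{it\Delta}\Pi g(t)\|_{L^4_{t,x}}\lesssim M^\e\|g\|_{V^2},\qquad
\Big\|\int^te^{-it'\Delta}\Pi R\,dt'\Big\|_{V^{4/3}}\lesssim M^\e\|R\|_{L^{4/3}_{t,x}} .
\end{equation}
The first bound follows from \eqref{bil} and the embedding $V^2\subset U^4$ \cite{HHK}, and it holds as well for right-continuous $g$. The second is the dual of the $L^4$ bound, applied on each interval of a partition. We shall also use $\|g\|_{V^q}\lesssim\|g\|_{V^p}^{p/q}\|g\|_{L^\infty L^2}^{1-p/q}$ for $p<q$.

\subsection{Splitting of the solution}
Apply Theorem \ref{t3} with $K$ large compared to $n/\eta$. Put $a=\eta/|Z^0|_s$, so that $a\sim M^{-s}$, and $h_0=a\sum Z^0_xe_x$. We follow the solution up to time $T/a^2$. Let $N=M^\vartheta$. The absolute constants $\gamma\gg\vartheta\gg s_0$ will be fixed in this order; $\kappa$ is then taken small depending on $T$ and $C$, and $M$ is taken large last. Implicit constants do not depend on $M$, and $\e>0$ is arbitrarily small.

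The background cannot be compared with the solution issued from $v_0$ over such a long time. We therefore define it by an equation which almost conserves an energy. Fix $x_0\in\Lambda$, let $\Pi_\Lambda$ be the projector on the modes of $\Lambda$, and let $v$ solve the ordinary differential equation
\begin{gather*}
iv_t+\Delta v=\Pi(F(v)+2Wv)+P_{\le N}R,\qquad v(0)=\Pi v_0,\\
R=F(u)-F(v)-2Wv,\qquad W=m(t)e_{x_0}^2,\qquad m=\|\Pi_\Lambda(u-v)\|^2 .
\end{gather*}
Then $h=\Pi u-v$ satisfies $ih_t+\Delta h=(\Pi-P_{\le N})R$ and $h(0)=h_0$. Write $h=U+w$ with $U=\Pi_\Lambda h$, and set
$$\varphi(t)=2\int_0^t\!\!\int|v|^2e_{x_0}^2,\qquad c=e^{i\varphi}e^{-it\Delta}U,\qquad g=e^{i\varphi}e^{-it\Delta}w .$$
Energy conservation gives $\|u\|_{H^1}\lesssim M$. Hence $u^\sharp=u-\Pi u$ satisfies $\|u^\sharp\|_{L^4(S^2)}\lesssim M^{-1}$. Let
$$\mathcal E=\int|\nabla v|^2+\tfrac12|v|^4+2W|v|^2 .$$
We assume that on an interval $[0,t_*]\subset[0,T/a^2]$
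\begin{equation}\label{boot}
\mathcal E\le\mathcal E(0)+1,\qquad m\le2m(0),\qquad\|w\|\le M^{-\gamma},
\end{equation}
and we shall improve the three bounds. They imply $\|v\|_{H^1}\lesssim1$ and, by Lemma \ref{upper}(1), $|\dot\varphi|\lesssim1$. Below, $I\subset[0,t_*]$ is an interval of length at most $2\pi$, and $I'$ is any subinterval of $I$.

If $|I'|\le M^{-4\e}$, then \eqref{str}, used with exponent $\e/4$, gives
$$\|h\|_{L^4(I')}\lesssim M^{\e/2}\big(a+M^{-3\e}+\|h\|_{L^4(I')}^3\big).$$
By continuity, $\|h\|_{L^4(I')}\lesssim M^{-2\e}$. Thus
\begin{equation}\label{short}
\|v\|_{L^4(I')}+\|U\|_{L^4(I')}+\|w\|_{L^4(I')}\lesssim M^{-\e}\qquad\text{if }|I'|\le M^{-4\e},
\end{equation}
and $\|R\|_{L^{4/3}(I\times S^2)}\lesssim1$. It follows that $v_t\in L^{4/3}(I;H^{-1})$ with bounded norm, and that $\|\dot c\|_{L^{4/3}(I)}\lesssim M^\e$. Interpolating with the $H^1$ bound,
\begin{equation}\label{hold}
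\|v(t)-v(t')\|_{L^4(S^2)}\lesssim|t-t'|^{1/16},\qquad\|c(t)-c(t')\|\lesssim M^\e|t-t'|^{1/4}.
\end{equation}

\subsection{Oscillatory terms}
By \emph{freezing at scale} $\varrho$ we mean the following. Cut $I'$ into $O(\varrho^8)$ intervals of length at most $\varrho^{-8}$. On each of them, with initial point $t_j$, replace $v$ by $v_j=P_{\le\varrho}v(t_j)$, replace $c$ and $e^{i\varphi}$ by their values at $t_j$, and replace $\dot\varphi$ by $2\int|v_j|^2e_{x_0}^2$. By \eqref{hold} and Sobolev's inequality, each replacement makes an error $O(M^\e\varrho^{-1/2})$, in $L^4(S^2)$ for $v$ and $U$. By \eqref{str}, the integrals below change by the same amount.

Let $S=F(v+U)-F(v)-2Wv$, that is,
$$S=2|v|^2U+v^2\overline U+2(|U|^2-W)v+U^2\overline v+|U|^2U .$$

\begin{lemma}\label{source}
There is an absolute $c_1>0$ such that
$$\Big\|\int_{I'}\big(e^{i\varphi}e^{-it\Delta}\Pi(S-\dot\varphi U)-\N(c)\big)dt\Big\|\lesssim M^{-c_1}.$$
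\end{lemma}
\begin{proof}
Freeze at scale $\varrho$, a small power of $M$. On each interval, $S-\dot\varphi U$ becomes a finite sum of terms $e^{-i\omega t}f$ with $\omega\in\Z$. By H\"older's inequality and Lemma \ref{upper}(1), $|\langle f,e_b\rangle|\lesssim L$ for $b\le M^4$. The modes with $|\lambda_b-\omega|\ge M^{1/4}$ therefore contribute $O(LM^{-1/8})$ in norm. We examine the other modes term by term.

For $|U|^2U$, by Theorem \ref{t3}(i), only the exact resonances remain, and they give $\N(c)$.

For $(2|v|^2-\dot\varphi)U$ we have $\omega=\lambda_x$ with $x\in\Lambda$, so $b=x$. The coefficient contains the factor $\int|v_j|^2(e_x^2-e_{x_0}^2)=O(\varrho^CL/M)$, by Lemma \ref{upper}(3). For $v^2\overline U$ no mode remains.

The diagonal part of $(|U|^2-W)v$ is $\sum|c_x|^2(e_x^2-e_{x_0}^2)v_j$, with $\omega=0$. Here $b\lesssim M^{1/8}$, and Lemma \ref{upper}(3) bounds each coefficient by $\varrho^Cb^{3/2}L/M$.

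In the remaining terms, $\omega=\lambda_x+\lambda_y$, or $\omega=\lambda_x-\lambda_y$ with $x\ne y$, so $|\omega|\gtrsim M^{3/2}$. At most one $b$ remains, and $x,y,b$ are nearly the sides of a right triangle with legs $\gtrsim M^{3/4}$. Lemma \ref{right} bounds the coefficient by $\varrho^CM^{-3/8}$.

The total is $O(M^\e(\varrho^{-1/2}+\varrho^CM^{-1/8}))$, and it remains to choose $\varrho$.
\end{proof}

Let $\Pi'=\Pi-P_{\le N}-\Pi_\Lambda$. For $f=\Pi'f$ put $\tilde f=e^{-i\varphi}e^{it\Delta}f$, and define the real-linear operators
\begin{align*}
\mathcal B(t)f&=e^{i\varphi}e^{-it\Delta}\Pi'\big[(2|v|^2-\dot\varphi+4\,\mathrm{Re}(\overline vU))\tilde f+(v^2+2vU)\overline{\tilde f}\,\big],\\
\mathcal D(t)f&=e^{i\varphi}e^{-it\Delta}\Pi'\big[2|U|^2\tilde f+U^2\overline{\tilde f}\,\big].
\end{align*}

\begin{lemma}\label{linear}
There is an absolute $c_2>0$ such that $\|\int_{I'}\mathcal B(t)f(t)\,dt\|\lesssim N^{-c_2}\|f\|_{V^{3/2}}$.
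\end{lemma}
\begin{proof}
Suppose first that $f$ is constant, and freeze at scale $\varrho$, a small power of $N$. On each interval we obtain finitely many matrices whose $(b',b)$ entry is $O(L/(1+|\omega|))$, where $\omega=\lambda_{b'}\pm\lambda_b$ or $\omega=\lambda_{b'}\pm\lambda_b\pm\lambda_x$ with $x\in\Lambda$. The eigenvalues $\lambda_b$ with $b>N$ are $N$-separated. Hence the entries with $|\omega|\ge N/2$ have row and column sums $O(L^2/N)$, and each row or column contains at most one other entry.

For $2|v|^2-\dot\varphi$ that entry is diagonal, and it is $O(\varrho^CL/N)$ by Lemma \ref{upper}(3). For $v^2$ there is none. For the terms containing $U$, the numbers $x,b,b'$ are nearly the sides of a right triangle with legs larger than $N$, and the entry is $O(\varrho^CN^{-1/2})$ by Lemma \ref{right}. Schur's test and a choice of $\varrho$ give a bound $N^{-c}\|f\|$ with $c>0$ absolute.

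In general, approximate $f$ by a step function with $O(j)$ steps, with uniform error $j^{-2/3}\|f\|_{V^{3/2}}$. The error in $V^2$ is then $O(j^{-1/6}\|f\|_{V^{3/2}})$. By \eqref{str} the integral is $O((jN^{-c}+M^\e j^{-1/6})\|f\|_{V^{3/2}})$, and we take $j=N^{c/2}$.
\end{proof}

\subsection{End of the proof of Proposition \ref{inst}}
Take $\gamma=c_1/20$, and put $\Omega=\sup_I\|w\|+M^{-2\gamma}$. We have
$$i\dot g=e^{i\varphi}e^{-it\Delta}\Pi'\big(S+(R-S)-\dot\varphi w\big).$$
The primitive of the term containing $S$ is $O(M^\e)$ in $V^{4/3}$, and uniformly $O(M^{-c_1})$ by Lemma \ref{source}. It is thus $O(M^{-2\gamma})$ in $V^{3/2}$. Moreover
$$|R-S|\lesssim(|v|+|U|+|w|+|u^\sharp|)^2(|w|+|u^\sharp|).$$
On the short intervals of \eqref{short}, the contribution of $w$ to this term is absorbed by means of \eqref{str}. Adding up these intervals, we get
\begin{equation}\label{var}
\|g\|_{V^{3/2}(I)}+\|w\|_{L^4(I\times S^2)}+\|R-S\|_{L^{4/3}(I\times S^2)}\lesssim M^\e\Omega .
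\end{equation}

\emph{The modes of $\Lambda$.} By Lemma \ref{source} and \eqref{var}, $i\dot c=\N(c)+f$, where $\|\int_{I'}f\|\lesssim M^{\e-\gamma}$. Since $\N$ preserves the norm, it follows that on $I$
\begin{equation}\label{slow}
|m(t)-m(t')|\lesssim M^{\e-\gamma},\qquad\|c(t)-c(t')\|\lesssim a^3M^\e .
\end{equation}
There are $O(a^{-2})$ periods and $s\ll\gamma$, so $m=m(0)(1+o(1))$. This improves the second bound in \eqref{boot}.

\emph{The other high modes.} Let $I=[t_0,t_1]$. By \eqref{var}, the terms of $R-S$ which are not linear in $w$ are $O(M^\e\Omega^2+M^{\e-1})$ in $L^{4/3}$. Choose $s_0$ so small that $N^{-c_2}+M^{-\gamma}\le a^4$. Lemmas \ref{source} and \ref{linear} then give, for $t\in I$,
$$g(t)=g(t_0)-i\int_{t_0}^t\mathcal Dg\,dt'+O(a^3\Omega).$$
The integral is $O(a^2M^\e\Omega)$. Hence $\Omega\lesssim\|g(t_0)\|+M^{-2\gamma}$, and by interpolation with \eqref{var},
$$\|g-g(t_0)\|_{V^2}\lesssim a^{1/2}M^\e\Omega .$$
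Using this and \eqref{slow}, we may replace $g$ and $c$ in the integral by their values at $t_0$, with an error $O(a^{9/4}\Omega)$.

If $|I|=2\pi$, the integral becomes $2\pi(\mathcal D_1+\mathcal D_2)g(t_0)$, where only exact resonances survive. The operator $\mathcal D_1$ comes from $2|U|^2$; it is self-adjoint, of norm $O(a^2M^\e)$. The antilinear operator $\mathcal D_2$ has entries $\sum\Gamma(x,y,b,b')c_xc_y$, summed over $x,y\in\Lambda$ with $x^2+y^2=b^2+b'^2$, for $b,b'\notin\Lambda$. Given $x,y,b$, there is at most one $b'$. By Theorem \ref{t3}(ii), $\|\mathcal D_2\|\le C'a^2\kappa L$, with $C'$ independent of $\kappa$. Since $\|1-2\pi i\mathcal D_1\|\le1+O(a^4M^\e)$,
$$\|g(t_1)\|\le(1+C''a^2\kappa L)\|g(t_0)\|+O(M^{-2\gamma}).$$
As $g(0)=0$, iteration yields $\|w\|\lesssim a^{-2}M^{C''T\kappa-2\gamma}$. For $\kappa$ small this improves the third bound in \eqref{boot}.

\emph{The background.} With $H=-\Delta v+F(v)+2Wv$,
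$$\dot{\mathcal E}=2\,\mathrm{Re}\,\langle P_{\le N}H,-iR\rangle+2\dot m\int e_{x_0}^2|v|^2 .$$
We have $\|P_{\le N}H\|_{L^\infty}\lesssim N^C$. By \eqref{var}, the part $R-S$ contributes $O(N^CM^{\e-\gamma})$ on $I$. The other two contributions have the form $\int\langle\psi,d\Phi\rangle$, with
$$\psi=e^{i\varphi}e^{-it\Delta}P_{\le N}H,\ \ \Phi=\int^te^{i\varphi}e^{-it'\Delta}P_{\le N}S\,dt',\qquad\text{or}\qquad\psi=\int e_{x_0}^2|v|^2,\ \ \Phi=m .$$
In both cases the $C^{1/16}$ norm of $\psi$ and the total variation of $\Phi$ are $O(N^C)$, by \eqref{hold} and the bounds preceding it. The increments of $\Phi$ are $O(M^{\e-\gamma})$, by Lemma \ref{source} and \eqref{slow}. Replacing $\psi$ by a step function with $M^{\gamma/2}$ equal steps, we find that $\mathcal E$ varies by $O(N^CM^{-\gamma/32})$ on $I$, with $C$ absolute. Fix $\vartheta$ with $C\vartheta<\gamma/64$, and take $2s_0<\gamma/64$. The total variation over $O(a^{-2})$ periods is then $o(1)$, which improves the first bound.

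Therefore \eqref{boot} holds up to time $T/a^2$. Put $Z(\tau)=a^{-1}(c+i\int_0^tf)$ at $t=\tau/a^2$. Then
$$|Z-a^{-1}c|+|i\dot Z-\N(Z)|\lesssim a^{-3}M^{\e-\gamma},$$
which is less than $M^{-\kappa}$. By Theorem \ref{t3}(iii), $|c(T/a^2)|_s\ge K\eta-o(1)$. Finally $\|\Pi_\Lambda v\|_{H^s}\lesssim M^{s-1}$, so $\|u(T/a^2)\|_{H^s}\gtrsim K\eta$ with an absolute constant. This proves Proposition \ref{inst}, and hence Theorem \ref{t1}.

\section{The case of $\R\times S^3$}
Here the background is avoided by a translation. Denote by $X$ the real variable and by $\tilde e_x$ the pullback of $e_x$ under the Hopf map $S^3\to S^2$. Then $(1-\Delta)\tilde e_x=x^2\tilde e_x$ and the coefficients $\Gamma$ are unchanged, so the resonant system is the same.

Let $s>1$, $K>1$ and $\eta>0$. Fix one set $\Lambda$ given by Theorem \ref{t3}, and the exact solution $Z$ of $i\dot Z=\N(Z)$ issued from $Z^0$. Let $\chi\in C_0^\infty(]-1,2[)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[0,1]$. For large $\ell$ put $a=\eta\,\ell^{-1/2}/|Z^0|_s$ and
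$$h_1=a\chi(X/\ell)\sum_{x\in\Lambda}Z_x\big(a^2\chi(X/\ell)^2t\big)e^{-it(x^2-1)}\tilde e_x,\qquad0\le t\le T/a^2 .$$
Then $\|h_1(0)\|_{H^s}\le2\eta$ for large $\ell$, and $\|h_1(T/a^2)\|_{H^s}\ge K\eta$.

By (i), the resonant part of $F(h_1)$ equals $(i\partial_t+\Delta_{S^3})h_1$. The rest is a finite sum of terms $a^3f(X/\ell,a^2t)e^{-i\omega t}\tilde e_b$ with $\omega\ne b^2-1$, where $f$ is smooth and compactly supported in its first variable. Adding to $h_1$ these terms divided by $\omega-b^2+1$, we obtain a function $h_2$. For a fixed integer $j\ge\max(s,3)$, it solves \eqref{nls} up to $O(\ell^{-2})$ in $H^j$, and it satisfies $\|h_2\|_{W^{j,\infty}}\lesssim a$ and $\|h_2-h_1\|_{H^j}\lesssim\ell^{-1}$.

Let $h$ be the exact solution with datum $h_2(0)$. Since $H^j$ is an algebra, $y=\|h-h_2\|_{H^j}$ obeys
$$\dot y\lesssim(a^2+y^2)y+\ell^{-2}.$$
Hence $y\lesssim\ell^{-1}\ll a$ on $[0,T/a^2]$. We now fix $\ell$ so large that $\|h(0)\|_{H^s}\le3\eta$ and $\|h(T/a^2)\|_{H^s}\ge K\eta/2$.

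Let $v_0\in C_0^\infty$ with $\|v_0\|_{H^s}<\eta_0$. Its solution $v$ belongs to $C([0,T/a^2];H^j)$ by \cite{DZZ}. Let $h^{X_0}$ be the translate of $h$ by $X_0$. As $X_0\to\infty$, the function $v+h^{X_0}$ solves \eqref{nls} up to an error which tends to $0$ in $C([0,T/a^2];H^j)$, and its two terms become orthogonal in $H^s$. By stability in $H^j$ on this fixed interval, the solution with datum $v_0+h^{X_0}(0)$ has $H^s$ norm at least $K\eta/3$ at time $T/a^2$.

Since $\eta$ and $K$ are arbitrary, for every $n$ the open set of data whose solution exceeds the norm $n$ at some positive time is dense in the ball. Baire's theorem completes the proof of Theorem \ref{t2}.

\end{document}
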